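\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\cc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Nonradial stable solutions of symmetric systems]{Rigidity and regularity for nonradial stable solutions of symmetric systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stable solutions of symmetric cooperative systems
$$-\Delta u=H(u)\quad\text{in }\Omega\subset\R^n,\qquad u:\Omega\to\R^m,$$
without radial symmetry. For $n\le9$ we prove an interior H\"older estimate and a global $L^\infty$ estimate in every bounded smooth domain, with no sign, growth or convexity condition on $H$. For nonnegative solutions the H\"older estimate holds up to the boundary. For $n\le10$ and $H\ge0$, entire stable solutions that are bounded below are constant. Both ranges of dimensions are optimal. We also show that the interior estimate and the Liouville theorem fail for nonsymmetric systems in every dimension $n\ge3$, and that for $7\le n\le9$ the H\"older exponent must depend on $m$.
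\end{abstract}

\maketitle

\section{Introduction}

We are concerned with classical solutions of
\begin{equation}\label{main}
-\Delta u=H(u)\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $u=(u_1,\dots,u_m)$ and $H\in C^1(\R^m;\R^m)$. Write $\HH_{ij}=\partial_jH_i(u)$ and $L=-\Delta-\HH$. Inequalities between vectors are meant componentwise. Fazly \cite{F} uses the following notion of stability.

\begin{dfn}\label{stable}
A solution $u$ of \eqref{main} is stable if $L\zeta=0$ for some $\zeta>0$.
\end{dfn}

Except in Theorem \ref{nonsym}, we assume that the system is symmetric in the sense of \cite{F} and cooperative along the solution:
\[
\text{(S)}\quad \partial_jH_i=\partial_iH_j\ \text{ on }\R^m,
\qquad\qquad
\text{(C)}\quad \HH_{ij}\ge0\ \text{ for } i\ne j .
\]
Both conditions are void for $m=1$. Multiplying $(L\zeta)_i=0$ by $\phi_i^2/\zeta_i$ and summing gives, as in \cite[Lemma 2.1]{F},
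\begin{equation}\label{Q}
Q(\phi):=\int|\nabla\phi|^2-\HH\phi\cdot\phi\ \ge0\qquad\text{for all }\phi\in C_c^\infty(\Omega;\R^m).
\end{equation}
Our estimates and Liouville theorems use only \eqref{Q}, and there ``stable'' may be read as \eqref{Q}. Condition (C) is not stated in \cite{F}, but the proof of the stability inequality there uses it, and it cannot be omitted. Indeed, let $v$ be any solution of $-\Delta v=f(v)$, and let $H(u)=f(\frac{u_1-u_2}2)(1,-1)$. Then (S) holds, and $u=(v,-v)$ satisfies Definition \ref{stable} with $\zeta=(1,1)$.

Consider first $\Omega=\R^n$. For $m=1$ and $H\ge0$, Dupaigne and Farina \cite{DF} proved that stable solutions bounded below are constant when $n\le10$. Sharp growth conditions are given in \cite{PZZ1,HZZ}, and for radial solutions in \cite{V}. For symmetric systems, Fazly \cite{F} proved that bounded stable solutions are constant if $n\le4$ and $H\ge0$, or if $2\le n\le10$ and the solution is radial.

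In this paper we raise the dimension in the first of these results from $4$ to the optimal value $10$, and we need only a lower bound on $u$ (Theorem \ref{liou}). It is suggested in \cite{F} that symmetry is essential. We confirm this in every dimension $n\ge3$ (Theorem \ref{nonsym}).

We turn to regularity. For $m=1$, radial stable solutions are bounded when $n\le9$ by Cabr\'e and Capella \cite{CC}. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} removed the radial symmetry. They assume $H\ge0$ in the interior, and that $H$ is nonnegative, nondecreasing and convex at the boundary. In the interior, the sign condition was removed by Peng, Zhang and Zhou \cite{PZZ2} for $n\le5$, and recently by Huang, Zhou and Zou \cite{HZZ} for $n\le9$. Whether the three boundary hypotheses can be relaxed is listed as open in \cite[\S3.5.5]{C}; work on the scalar boundary problem is announced in \cite{HZZ}. For symmetric systems with general nonlinearities, the results known to us cover radial solutions for $n\le9$ \cite{CF,F} and extremal solutions in convex domains for $n\le3$ \cite{CF,CSM}.

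Our main result is Theorem \ref{reg}. For $n\le9$, every $m$, every $H$ satisfying (S) and (C), and every bounded smooth domain, it gives
\[
\|u\|_{L^\infty(\Omega)}\le C(\Omega,m)\,\|\nabla u\|_{L^2(\Omega)}
\]
for all stable solutions vanishing on $\partial\Omega$. It also gives H\"older estimates in the interior and, if $u\ge0$, up to the boundary. Thus radial symmetry can be dropped from the a priori bound of \cite[Theorem 4.1(i)]{F}. Already for $m=1$, the theorem removes convexity from the global H\"older estimate of \cite{CFRS}.

Section \ref{s2} collects the consequences of stability that we need. Section \ref{s3} contains the Liouville theorem and the counterexamples. Regularity is proved in Section \ref{s4}.

\section{Stability inequalities for symmetric systems}\label{s2}

We treat interior and boundary points together. Let $0\le\delta\le1$. A stable solution $u\in C^2(\overline\Omega)$ is called \emph{$\delta$-flat} in either of the following cases.
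\begin{itemize}
\item \emph{Interior case:} $\Omega=B_1$. We put $\Sigma=\emptyset$ and $\gamma=0$.
\item \emph{Boundary case:} $\Omega=B_1\cap\{x_n>\gamma(x')\}$ and $u=0$ on $\Sigma=B_1\cap\{x_n=\gamma(x')\}$. Here $\gamma$ is smooth, $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|D^2\gamma|+|D^3\gamma|\le\delta$.
\end{itemize}
Since $H$ is arbitrary, this class is preserved by $u\mapsto tu(s\,\cdot)$ for $t>0$ and $0<s\le1$. It is also preserved by adding variables on which $u$ does not depend. Integrals are restricted to $\Omega$. A \emph{test function} is a Lipschitz map that vanishes on $\Sigma$ and near $\partial B_1$. Locally up to $\Sigma$ we have $u\in W^{3,p}$ for all $p<\infty$, and $L\partial_ku=0$.

Put $r=|x|$ and
\[
X=x+(x'\cdot\nabla\gamma-\gamma)e_n,\qquad \cc=X\cdot\nabla u,\qquad N=\frac{(-\nabla\gamma,1)}{\sqrt{1+|\nabla\gamma|^2}} .
\]
On $\Sigma$ we have $X\cdot N=0$, hence $\cc=0$. Summing over repeated indices,
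\begin{equation}\label{Lc}
L\cc=-2\,\partial_aX^b\,\partial_{ab}u-\Delta X\cdot\nabla u .
\end{equation}
The next two lemmas adapt scalar arguments from \cite{CFRS,PZZ1}.

\begin{lemma}\label{dil}
If $u$ is $\delta$-flat and $\eta(r)$ is Lipschitz with compact support in $B_1$, then
\begin{align*}
Q(\eta\cc)={}&\int(r^2\eta'^2+4r\eta\eta')|u_r|^2-\big((n-2)\eta^2+2r\eta\eta'\big)|\nabla u|^2\\
&+O(\delta)\int r(\eta^2+r^2\eta'^2)|\nabla u|^2 .
\end{align*}
\end{lemma}

\begin{proof}
We have $Q(\eta\cc)=\int\eta'^2|\cc|^2+\eta^2\cc\cdot L\cc$. Let $M_{ab}=\partial_au\cdot\partial_bu$. Then
\[
2\,\partial_ku\cdot\partial_{ab}u=\partial_aM_{kb}+\partial_bM_{ka}-\partial_kM_{ab}.
\]
Use this and \eqref{Lc}, and integrate by parts. There are no boundary terms, because $X^kM_{kb}=0$ and $X\cdot N=0$ on $\Sigma$. We find
\[
\int\eta^2\cc\cdot L\cc=\int(M_{kb}\partial_a+M_{ka}\partial_b-M_{ab}\partial_k)(\eta^2X^k\partial_aX^b)-\eta^2X^k\Delta X^bM_{kb}.
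\]
For $X=x$ this gives the stated formula without error term. In general, use $|D^j(X-x)|\le C\delta r^{2-j}$ for $j=0,1,2$.
\end{proof}

Fix a radial cutoff $\xi\in C_c^\infty(B_1)$ with $\xi=1$ on $B_{1/2}$.

\begin{lemma}\label{morrey}
Let $n\ge3$ and $a=\min\{n-2,\,2+2\sqrt{n-1}\}$, so that $a=n-2$ for $n\le10$. If $u$ is $\delta$-flat and $\delta\le\delta(n)$, then
\[
\int_{B_s}|\nabla u|^2\le C_ns^a\int_{B_1}|\nabla u|^2\qquad\text{for }0<s\le1 .
\]
\end{lemma}

\begin{proof}
For $s<1/2$ take $\eta=\max\{r,s\}^{-a/2}\xi$ in Lemma \ref{dil}. On $\{s<r<1/2\}$ the main integrand is
\[
r^{-a}\Big[\big(\tfrac{a^2}4-2a\big)|u_r|^2-(n-2-a)|\nabla u|^2\Big]\le r^{-a}\big(\tfrac{a^2}4-a-n+2\big)|u_r|^2\le0 .
\]
Let $\Theta=\sup_{t\le1}t^{-a}\int_{B_t}|\nabla u|^2$, which is finite. Summing over dyadic annuli bounds the error term by $C\delta\Theta$. Hence
\[
(n-2)s^{-a}\int_{B_s}|\nabla u|^2\le C\int_{B_1}|\nabla u|^2+C\delta\Theta .
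\]
Take the supremum over $s$ and absorb the last term.
\end{proof}

Let $\Sp$ be the unit sphere of $\R^n$. For a scalar function $v\in C^2$ put
\[
w=|\nabla v|,\qquad \nu=\frac{\nabla v}{w},\qquad A=\frac{D^2v-\Delta v\ \nu\otimes\nu}{w}.
\]
Products that contain a factor $w$ are set to zero where $w=0$. The matrix $A$ is symmetric and traceless. With $P=I-\nu\otimes\nu$ we have
\begin{equation}\label{gradw}
\nabla w=wA\nu+\Delta v\ \nu,\qquad \partial_k\nu=PAe_k .
\end{equation}
The entry $\nu\cdot A\nu$ equals $-\operatorname{tr}(PA)$, so $|A|\le C_n|\nabla\nu|$. For a smooth function $h(x,\nu)$ and a smooth vector field $Z(x,\nu)$ on $\R^n\times\Sp$, define
\begin{equation}\label{D}
Dh=\nabla_xh+A\nabla_{\Sp}h,\qquad \Div Z=\sum_kD_kZ^k .
\end{equation}
Then $Dh$ is the gradient of $h(x,\nu(x))$. The field $w^2Z(x,\nu(x))$ is $C^1$, and
\begin{equation}\label{divZ}
\dv(w^2Z)=w^2(\Div Z+2Z\cdot A\nu)+2w\,\Delta v\ Z\cdot\nu .
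\end{equation}
For $Z=h\nu$ this reads
\begin{equation}\label{divh}
2wh\,\Delta v=\dv(w^2h\nu)-w^2(\nu\cdot Dh+h\,\nu\cdot A\nu).
\end{equation}
For $v=u_i$ we write $w_i$, $\nu_i$, $A_i$ and $h_i=h(x,\nu_i)$. We call $h\in C_c^\infty(B_1\times\Sp)$ \emph{admissible} if $h(x,N)=0$ for $x\in\Sigma$. If $u\ge0$, then $\nabla u_i=w_iN$ on $\Sigma$, so $(w_ih_i)_i$ is a test function.

In the interior, part (i) below is the inequality of Sternberg and Zumbrun \cite{SZ}, extended to systems in \cite{FG}. The test function $|\nabla u|-N\cdot\nabla u$ used at the boundary comes from \cite{CFRS}.

\begin{lemma}\label{sz}
Let $u$ be $\delta$-flat, with $u\ge0$ in the boundary case. Let $U'\Subset U\subset B_1$ be open. With $C=C(U',U)$ we have
\begin{enumerate}
\item[(i)] $\sum_i\int_{U'}w_i^2|A_i|^2\le C\int_U|\nabla u|^2$;
\item[(ii)] $Q\big((w_ih_i)_i\big)\le C\|h\|_{C^1}^2\int_U|\nabla u|^2$ for admissible $h$ supported in $U'\times\Sp$.
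\end{enumerate}
\end{lemma}

\begin{proof}
For scalar or vector functions $f,g$ of $(x,\nu)$ set
\[
\Gamma_i(f,g)=w_i^2\,\nabla f_i\cdot\nabla g_i+\frac12\sum_j\HH_{ij}w_iw_j\,(f_i-f_j)\cdot(g_i-g_j).
\]
By (C), $\Gamma_i(f):=\Gamma_i(f,f)\ge w_i^2|\nabla f_i|^2$. Let $h$ be admissible. Test $(L\partial_ku)_i=0$ with $h_i^2\partial_ku_i$ and sum over $i$ and $k$. Since $|D^2u_i|^2=|\nabla w_i|^2+w_i^2|\nabla\nu_i|^2$ a.e., we obtain
\begin{align}
Q\big((w_ih_i)_i\big)&=\int\sum_iw_i^2\big(|\nabla h_i|^2-h_i^2|\nabla\nu_i|^2\big)+\sum_{i,j}\HH_{ij}w_iw_j(h_i^2\,\nu_i\cdot\nu_j-h_ih_j)\notag\\
&=\sum_i\int\Gamma_i(h)-h_i^2\,\Gamma_i(\nu),\label{QG}
\end{align}
where the second equality uses (S). If $Y$ has admissible components and $Y\cdot\nu=0$, then testing with $w_iY_i^k$ gives in the same way
\begin{equation}\label{hm}
\sum_i\int\Gamma_i(\nu,Y)=0 .
\end{equation}
Take $\eta\in C_c^\infty(U)$ with $0\le\eta\le1$ and $\eta=1$ on $U'$. We claim that
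\begin{equation}\label{Gnu}
\sum_i\int\eta^2\,\Gamma_i(\nu)\le C\int_U|\nabla u|^2 .
\end{equation}
In the interior case, take $h=\eta$ in \eqref{QG}. In the boundary case, put $t=N\cdot\nu$ and take
\[
h=\eta(1-t),\qquad Y=\eta^2(t-2)(N-t\nu).
\]
For scalar $g$ we have $\sum_i\Gamma_i(\nu,g\nu)=\sum_ig_i\Gamma_i(\nu)$. If $N$ is constant, we also have $\Gamma_i(\nu,gN)=\Gamma_i(t,g)$. So, up to terms in which a derivative falls on $\eta$ or $N$, the integrands of \eqref{QG} and \eqref{hm} are respectively
\[
\eta^2\sum_i\big[\Gamma_i(t)-(1-t_i)^2\Gamma_i(\nu)\big]
\quad\text{and}\quad
\eta^2\sum_i\big[\Gamma_i(t)-(t_i^2-2t_i)\Gamma_i(\nu)\big].
\]
The omitted terms are supported in $U$ and bounded by $C\sum_iw_i^2(1+\eta|\nabla\nu_i|)$. Subtract \eqref{hm} from \eqref{QG}, and use $Q\ge0$ and Young's inequality. This proves \eqref{Gnu}, and hence (i). Part (ii) follows from \eqref{QG}, \eqref{Gnu} and $\Gamma_i(h)\le C\|h\|_{C^1}^2(w_i^2+\Gamma_i(\nu))$.
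\end{proof}

\section{Liouville theorems for symmetric systems}\label{s3}

\subsection{A Liouville theorem up to dimension ten}
The proof of the following theorem follows the scalar arguments of \cite{CFRS,DF,PZZ1}.

\begin{thm}\label{liou}
Let $u$ be a nonconstant stable solution of \eqref{main} in $\R^n$ with $H(u)\ge0$. Put $\ell(R)=\sum_i\min_{\overline B_R}u_i$. There is $c>0$ such that, for all large $R$,
\[
\ell(R)\le-c\log R\ \ \text{if }n\le10,\qquad
\ell(R)-\ell(4R)\ge cR^{2-\frac n2+\sqrt{n-1}}\ \ \text{if }n\ge11 .
\]
In particular, if $n\le10$ and $H\ge0$, every stable solution in $\R^n$ that is bounded below is constant.
\end{thm}

\begin{proof}
By adding variables we may assume $n\ge3$. We first show that
\begin{equation}\label{cacc}
\|\nabla u\|_{L^2(B_{1/2})}\le C\|u\|_{L^1(B_1)} .
\end{equation}
Integrate \eqref{divh} with $h=\xi^2$, and use $\Delta u_i\le0$ and Lemma \ref{sz}(i). This gives $\int_{B_{1/2}}w_i|\Delta u_i|\le C\int_{B_1}|\nabla u|^2$. By \eqref{gradw}, the same bound holds for $\|w_i^2\|_{W^{1,1}(B_{1/2})}$, and so for $\|w_i^2\|_{L^{n/(n-1)}(B_{1/2})}$. Superharmonic functions satisfy $\|\nabla u_i\|_{L^1(B_{1/2})}\le C\|u_i\|_{L^1(B_1)}$. By interpolation,
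\[
\|\nabla u\|_{L^2(B_{1/2})}\le\eps\|\nabla u\|_{L^2(B_1)}+C_\eps\|u\|_{L^1(B_1)}\qquad\text{for every }\eps>0 .
\]
The rescaled inequality holds in every ball. The standard covering and absorption argument, as in \cite[Proposition 2.5]{CFRS}, then gives \eqref{cacc}.

Let $\ell_i(R)=\min_{\overline B_R}u_i=u_i(y)$ with $|y|\le R$. The function $u_i-\ell_i(4R)$ is nonnegative and superharmonic in $B_{2R}(y)\supset B_R$. So its mean over $B_R$ is at most $2^n(\ell_i(R)-\ell_i(4R))$. Apply \eqref{cacc} to $u(R\,\cdot)-(\ell_i(4R))_i$. Together with Lemma \ref{morrey}, this gives for large $R$
\[
cR^{a+2-n}\le R^{2-n}\int_{B_{R/2}}|\nabla u|^2\le C\big(\ell(R)-\ell(4R)\big)^2 .
\]
For $n\ge11$ this is the assertion. For $n\le10$ we have $a=n-2$, and we sum over $R=4^k$.
\end{proof}

For $n\ge10$ these rates are attained already by radial scalar solutions \cite[Example 3.1]{V}. The sign condition is needed because of the layer solution $\tanh(x_1/\sqrt2)$ of the Allen--Cahn equation.

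\subsection{Two counterexamples}
The first shows that (S) cannot be removed, even for radial solutions.

\begin{thm}\label{nonsym}
For every $n\ge3$ there is $H\in C^1(\R^5;\R^5)$, with $H\ge0$ and $\partial_jH_i\ge0$ for $i\neq j$, such that \eqref{main} has a nonconstant bounded radial solution in $\R^n$ that is stable in the sense of Definition \ref{stable}.
\end{thm}

\begin{proof}
Say that $g(r)$ has \emph{degree} $d$ if $g(16r)=16^dg(r)$ for all large $r$. Let $I_{-1}=(0,1]$ and $I_k=[2^k,2^{k+1}]$ for $k\ge0$. For $i=1,\dots,4$, let $J_i$ be the union of the $I_k$ with $k\equiv i \pmod 4$.

Choose a smooth $p_i>0$ of degree $-9/8$ such that $p_i/r$ is constant near $0$ and near each interval of $J_i$, and such that $h_i:=r^{1-n}(r^{n-1}p_i)'>0$. This is possible because over one period $r^{n-1}p_i$ has to grow by the factor $16^{n-17/8}$, which exceeds $2^n$. Then $u_i=\int_r^\infty p_i$ is bounded and $-\Delta u_i=h_i$.

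Let $\tau^{(-1)}=1/r$ and $\tau^{(k)}=c_k\big(1+(2^k/r)^{n-2}\big)/r$ for $k\ge0$, where $c_k$ is fixed by $\tau^{(k)}(2^k)=\tau^{(k-1)}(2^k)$. Define $\tau=\tau^{(k)}$ on $I_k$. This function has negative degree. Each quotient $\tau^{(k)}/\tau^{(k-1)}$ is strictly decreasing, so $\tau^{(k)}>\tau$ just outside $I_k$. Hence there are smooth functions $\tau_i$, of the same degree as $\tau$, such that $\tau_i=\tau^{(k)}$ near each $I_k\subset J_i$, $\tau_i>\tau$ off $J_i$, and $r\tau_i$ is constant near $0$.

Put $\zeta_i=\tau_ip_i$ and $e_i=-\Delta\zeta_i+\tau_ih_i'$. Then $e_i$ vanishes near $0$ and near $J_i$, so $\tau_i>\tau=\min_j\tau_j$ on its support. By a partition of unity there are smooth $V_{ij}\ge0$ ($j\le4$, $j\ne i$) of degree $-2$, vanishing near $0$, such that
\[
V_{i5}:=e_i+\sum_{j\le4,\ j\ne i}V_{ij}\,p_j(\tau_i-\tau_j)\ge0 .
\]
Set $u_5=0$, $H_5=0$ and $\zeta_5=1$. For $i\le4$ and $0<v_i<u_i(0)$, let $r=u_i^{-1}(v_i)$ and
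\[
H_i(v)=h_i(r)\Big[1+\tanh\Big(\frac1{h_i(r)}\sum_{j\ne i}V_{ij}(r)\big(v_j-u_j(r)\big)\Big)\Big].
\]
Put $H_i=0$ for $v_i\le0$ and $H_i=h_i(0)$ for $v_i\ge u_i(0)$. As $v_i\downarrow0$ with $v$ bounded, $H_i$ and $\nabla H_i$ are $O(r^{-15/8})$. So $H\in C^1$, and $H$ has the required signs.

Along $u$ we have $H_i(u)=h_i$ and $\HH_{ij}=V_{ij}$ for $j\ne i$. Differentiating the first identity gives $\sum_{j\le4}\HH_{ij}p_j=-h_i'$. Therefore
\[
(L\zeta)_i=e_i+\sum_{j\le4,\ j\ne i}V_{ij}\,p_j(\tau_i-\tau_j)-V_{i5}=0\quad(i\le4),\qquad (L\zeta)_5=0 .\qedhere
\]
\end{proof}

By \cite[Theorem 3.4]{F}, nonconstant radial stable solutions grow at least like $r^{2-n/2+\sqrt{n-1}}$ when $2\le n\le9$, whatever $m$ is. For $7\le n\le9$, no positive power works for all $m$ once radial symmetry is dropped.

\begin{thm}\label{slow}
Let $n\ge7$ and $0<\eps<1$. There are $m$, a smooth $H$ and a solution $u:\R^n\to\R^m$ of \eqref{main}, satisfying {\rm(S)}, {\rm(C)} and Definition \ref{stable}, such that $|u|\sim cr^\eps$ with $c>0$ and $|\nabla u|=O(r^{\eps-1})$ as $r\to\infty$.
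\end{thm}

\begin{proof}
Let $\lambda(r)>0$ be smooth, nonincreasing and constant near $0$. Assume that $r^2\lambda\le n-1-\eps(n-2+\eps)$, with equality for $r\ge1$. Let $\varphi$ solve
\[
\varphi''+\frac{n-1}r\varphi'=\Big(\frac{n-1}{r^2}-\lambda\Big)\varphi,\qquad \varphi\sim r\ \text{ as }r\to0 .
\]
Then $\varphi'>0$, and $\varphi=c\,r^\eps+c'r^{2-n-\eps}$ for $r\ge1$, with $c>0$. So $W=\varphi(r)x/r$ is a diffeomorphism of $\R^n$, and $-\Delta W=\lambda W=\nabla F_0(W)$ for a smooth radial function $F_0$. Let $R_x$ be the reflection across $x^\perp$. Then
\[
D^2F_0(W)=(\lambda-K)I+KR_x,\qquad K=-\frac{\lambda'\varphi}{2\varphi'} .
\]
Here $0\le K\le Cr^{-2}$, and $K=0$ near the origin.

Let $p(t)=c_d(1+t)^d$, normalized so that $p(e\cdot\omega)$ has mean $1$ over $\omega\in\Sp$ for $e\in\Sp$. The mean of $p(e\cdot\omega)\,\omega$ is $\kappa e$, and $\kappa\to1$ as $d\to\infty$. Fix $d\ge1$ so large that
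\[
\lambda+(\kappa^{-1}-1)K\le\frac{n-1}{r^2}\le\frac{(n-2)^2}{4r^2}.
\]
By Carath\'eodory's theorem there are points $\omega_1,\dots,\omega_m\in\Sp$ and weights $a_i>0$ that reproduce the mean of every polynomial of degree at most $d+1$. Define
\[
(Ey)_i=\sqrt{na_i}\ \omega_i\cdot y,\qquad T_{ij}(x)=\sqrt{a_ia_j}\ p(\omega_i\cdot R_x\omega_j),\qquad V=(\lambda-K)I+\kappa^{-1}KT .
\]
Then $E:\R^n\to\R^m$ is an isometric embedding. The matrix $T$ is symmetric, has nonnegative entries, fixes the vector $(\sqrt{a_i})_i$, and satisfies $TE=\kappa ER_x$. Hence $VE=E\,D^2F_0(W)$. For $z\perp E\R^n$ put
\[
F(Ey+z)=F_0(y)+\tfrac12\,z\cdot V(W^{-1}(y))\,z .
\]
With $H=\nabla F$, the map $u=EW$ solves \eqref{main} and $\HH=V$. By Hardy's inequality, the scalar equation $-\Delta\psi=(\lambda+(\kappa^{-1}-1)K)\psi$ has a positive solution in $\R^n$. Then $\zeta_i=\sqrt{a_i}\,\psi$ solves $L\zeta=0$.
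\end{proof}

\section{Regularity results for symmetric systems}\label{s4}

We now state the main theorem. Its constants do not depend on $H$.

\begin{thm}\label{reg}
Let $2\le n\le9$ and $m\ge1$. There is $\alpha=\alpha(n,m)\in(0,1)$ such that the following holds for every stable solution $u$ of \eqref{main} under {\rm(S)} and {\rm(C)}.
\begin{enumerate}
\item[(i)] If $\Omega=B_1$, then $[u]_{C^\alpha(\overline B_{1/2})}\le C_{n,m}\|\nabla u\|_{L^2(B_1)}$.
\end{enumerate}
Let now $\Omega$ be bounded and smooth, $u\in C^2(\overline\Omega)$ and $u=0$ on $\partial\Omega$. With $C=C(\Omega,m)$:
\begin{enumerate}
\item[(ii)] $\|u\|_{L^\infty(\Omega)}\le C\|\nabla u\|_{L^2(\Omega)}$.
\item[(iii)] If $u\ge0$, then $\|u\|_{C^\alpha(\overline\Omega)}\le C\|\nabla u\|_{L^2(\Omega)}$.
\item[(iv)] If $u\ge0$, and all $H_i$ and $\partial_jH_i$ are nonnegative on $[0,\infty)^m$, then $\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}$.
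\end{enumerate}
\end{thm}

As in \cite{CFRS}, the task is to exclude solutions that are almost homogeneous of degree zero. For these, stability makes the reaction term small in a weak sense. In the scalar case this observation, and the traceless matrix $wA$, appear in \cite{HZZ}. For a system only a sum over the components is small, and the components may exchange energy. We therefore pass to the limit in the joint distribution of the directions $\nu_i$. We show that the limit has at most $2m$ directions at almost every point, and we prove a Bochner formula for such measures.

\subsection{Measures with finitely many directions}
For a measure $\mu=\mu_x\,dx$ on $U\times\Sp$ we write $\av f(x)=\int_\Sp f(x,\cdot)\,d\mu_x$. The measures $\mu_x$ are not normalized. For $v\in C^2(U)$, let $\mu[v]$ be the image of $w^2dx$ under $x\mapsto(x,\nu(x))$. The first lemma reflects the fact that level sets of one function do not cross.

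\begin{lemma}\label{cross}
Let $n\ge3$. Let $v_k\in C^2(U)$ satisfy $\int_Uw^2(1+|A|^2)\le C$, and suppose that $\mu[v_k]\rightharpoonup\mu_x\,dx$. Then for a.e.\ $x$ the measure $\mu_x$ is carried by two antipodal points.
\end{lemma}

\begin{proof}
Let $e,\tilde e\in\Sp$ be linearly independent. Let $h,\tilde h\ge0$ be smooth functions on $\Sp$, positive at $e$ and $\tilde e$ respectively, and supported within a small distance $\tau$ of these points. Countably many sets $\{h>0\}\times\{\tilde h>0\}$ cover all independent pairs. So it suffices to show that $\min\{\av h,\av{\tilde h}\}=0$ a.e.

Write $x=(y,z)\in\R^2\times\R^{n-2}$ with $\R^2=\operatorname{span}(e,\tilde e)$. Let $\mathbb D_s$ be the disc of radius $s$ about a point $y_0$. We claim that, if $K$ is large and $\tau$ is small in terms of $e$ and $\tilde e$, then for $v=v_k$ and each $z$ with $\overline{\mathbb D}_{Ks}\times\{z\}\subset U$,
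\begin{equation}\label{slice}
\min\Big\{\int_{\mathbb D_s}w^2h(\nu)\,dy,\ \int_{\mathbb D_s}w^2\tilde h(\nu)\,dy\Big\}\le Cs\int_{\mathbb D_{Ks}}w^2|A|\,dy .
\end{equation}
Let $g=wh(\nu)$ and $O=\{y\in\mathbb D_{Ks}:g>0\}$. In $O$ we have $|\nabla_yv|\ge w/2$, and the direction of $\nabla_yv$ is within $C\tau$ of $e$. So every component of a level set of $v(\cdot,z)$ in $O$ is a graph of slope at most $C\tau$ over an interval of $e^\perp$. It has length at most $Cs$. Each of its two endpoints lies on $\partial\mathbb D_{Ks}$ or in $\{g=0\}$. Call such an arc \emph{long} if it meets $\mathbb D_s$ and both endpoints lie on $\partial\mathbb D_{Ks}$.

A long arc for $h$ and a long arc for $\tilde h$ would have alternating endpoints on the circle, so they would meet. This is impossible because $h\tilde h=0$. Suppose, say, that $h$ has no long arc. Then $g$ vanishes at an endpoint of every arc $\ell$ that meets $\mathbb D_s$. The tangent of $\ell$ is orthogonal to $\nu$, so by \eqref{gradw} the derivative of $g$ along $\ell$ is bounded by $Cw|A|$. Hence $\int_\ell g\le Cs\int_\ell w|A|$. The coarea formula gives \eqref{slice}.

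Fix a nonzero smooth $\psi_0$, supported in the unit disc, with $0\le\psi_0\le1$. Put $\psi(y)=\psi_0((y-y_0)/s)$ and $I_k(z)=\int\psi\,w^2h(\nu)\,dy$. For $l\ge3$ the field
\[
Z=\psi h\Big(e_l-\frac{\nu\cdot e_l}{\nu\cdot e}\,e\Big)
\]
is orthogonal to $\nu$. Integrating \eqref{divZ} in $y$ gives $|\partial_lI_k|\le C_s\int_{\mathbb D_s}w^2(1+|A|)\,dy$. So $I_k$ is bounded in $W^{1,1}_{loc}$, and it converges in $L^1_{loc}$ to $I=\int\psi\av h\,dy$. The same holds for $\tilde h$, with limit $\tilde I$.

Let $\sigma$ be a subsequential weak limit of $w^2|A|\,dx$, and let $x_0=(y_0,z_0)$. By \eqref{slice},
\[
\int_{|z-z_0|<s}\min\{I,\tilde I\}\,dz\le Cs\,\sigma\big(B_{2Ks}(x_0)\big).
\]
Almost every $x_0$ is a Lebesgue point of $\av h$ and $\av{\tilde h}$ at which $\sigma$ has finite density. At such a point the left side is $\big(c\min\{\av h,\av{\tilde h}\}(x_0)+o(1)\big)s^n$ with $c>0$, and the right side is $O(s^{n+1})$. Let $s\to0$.
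\end{proof}

For $\mu=\mu[v]$ with $v$ harmonic, the next lemma is the identity $\Delta|\nabla v|^2=2|D^2v|^2$.

\begin{lemma}\label{bochner}
Let $\mu=\mu_x\,dx$ be a Radon measure on $U\times\Sp$ such that each $\mu_x$ consists of at most $K$ atoms. Let $A\in L^2_{loc}(\mu)$ be a symmetric traceless matrix field, and define $D$ and $\Div$ by \eqref{D}. Suppose that
\begin{equation}\label{kin}
\int(\Div Z+2Z\cdot A\nu)\,d\mu=0\qquad\text{for all }Z\in C_c^\infty(U\times\Sp;\R^n).
\end{equation}
Then $\Delta\av1=2\av{|A|^2}$ in the sense of distributions.
\end{lemma}

\begin{proof}
After shrinking $U$, we may assume that $U$ is a ball, $\mu$ is finite and $A\in L^2(\mu)$. Put $b=2A\nu$. Then \eqref{kin} says that $\nabla\av f=\av{Df+fb}$ for smooth $f$. Fix $k,l$ and write $p\wedge p'=p_kp'_l-p_lp'_k$. We shall prove that
\begin{equation}\label{jac}
\int(Df+fb)\wedge Dg\ d\mu=0
\end{equation}
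for $f\in C_c^\infty(U\times\Sp)$ and $g\in C^\infty(\Sp)$.

This implies the lemma. Take $f=\psi(x)\,\nu\cdot e_k$ and $g=\nu\cdot e_l$, and sum over $k,l$. With $\beta=\nu\cdot A\nu$ we have $D_k\nu=PAe_k$ and $\Div\nu=-\beta$. So the integrand becomes
\[
-\beta\,\nu\cdot\nabla\psi-\psi\beta^2-\nabla\psi\cdot PA\nu-\psi\big(|PAP|^2+2|PA\nu|^2\big)=-\nabla\psi\cdot A\nu-\psi|A|^2 .
\]
Since $\nabla\av1=2\av{A\nu}$, the conclusion follows.

\emph{Step 1: weak derivatives.} Let $\mathcal W$ be the space of bounded Borel functions $f$ on $U\times\Sp$ for which there is $Df\in L^2(\mu;\R^n)$ with
\[
\nabla\av{\theta f}=\av{\theta Df+f(D\theta+\theta b)}\qquad\text{for all }\theta\in C^\infty(\Sp).
\]
It contains the functions in \eqref{jac}. The derivative is \emph{local}: if $f=0$ $\mu$-a.e.\ on $E\times O$, with $E$ measurable and $O$ open, then $Df=0$ $\mu$-a.e.\ there. Indeed, for $\theta\in C_c^\infty(O)$ the $W^{1,1}$ function $\av{\theta f}$ vanishes on $E$. So its gradient vanishes a.e.\ on $E$, where it equals $\av{\theta Df}$. Now let $\theta$ run through a countable dense set.

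\emph{Step 2: local averages.} Let $\vartheta\in C^\infty(\Sp)$ and $M=\av{\vartheta^2}$. For $f\in\mathcal W$ put
\[
\bar f=\frac{\av{\vartheta^2f}}M,\qquad G_f=\frac{\av{\vartheta^2Df+(f-\bar f)(D(\vartheta^2)+\vartheta^2b)}}M ,
\]
and set both equal to zero where $M=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Gf}
M|G_f|^2\le C\av{\vartheta^2|Df|^2+|f-\bar f|^2(\vartheta^2+|\nabla_\Sp\vartheta|^2)|A|^2}.
\end{equation}
Let $\theta\in C^\infty(\Sp)$ be supported in $\{\vartheta=1\}$. We claim that
\begin{equation}\label{prod}
\theta\bar f\in\mathcal W,\qquad D(\theta\bar f)=\bar fD\theta+\theta G_f .
\end{equation}
We also claim that, if $f,g\in\mathcal W$ and $f$ has compact support, then
\begin{equation}\label{jac0}
\int_U\big(\av\theta G_f+\bar f\,\nabla\av\theta\big)\wedge G_g\,dx=0 .
\end{equation}
To see this, put $\bar f_t=\av{\vartheta^2f}/(M+t)$ and $a_t=\av\theta/(1+tM)$ for $t>0$. These functions are bounded. With $\chi=\av{|Df|^2+|Dg|^2+|A|^2}^{1/2}\in L^2(U)$ we have, uniformly in $t$,
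\[
|\bar f_t|\le C,\qquad |a_t|\le CM,\qquad |\nabla\bar f_t|\le\frac{C\sqrt M\chi}{M+t},\qquad |\nabla a_t|\le\frac{C\sqrt M\chi}{1+tM}.
\]
So $\bar f_t$, $\bar g_t$ and $a_t$ belong to $H^1\cap L^\infty$. Therefore $\int\nabla(a_t\bar f_t)\wedge\nabla\bar g_t=0$. The integrand is bounded by $C\chi^2$, and $\nabla\bar f_t\to G_f$, $\nabla\bar g_t\to G_g$ a.e.\ as $t\to0$. This gives \eqref{jac0}. Letting $t\to0$ in the product rule for $\bar f_t\av{\theta'\theta}$, with $\theta'\in C^\infty(\Sp)$, gives \eqref{prod} by the same bounds.

\emph{Step 3: an averaging operator.} For $0<\eps\le1$ take a smooth partition of unity $\{\theta_a\}$ on $\Sp$, with $\theta_a$ supported in the open ball $B_\eps(y_a)$. Take cutoffs $0\le\vartheta_a\le1$, equal to $1$ on $B_{2\eps}(y_a)$ and supported in $B_{3\eps}(y_a)$. We choose these with bounded overlap and with gradients at most $C/\eps$. Let $\bar f_a$ and $G_{f,a}$ correspond to $\vartheta_a$, and put
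\[
T_\eps f=\sum_a\theta_a\bar f_a\in\mathcal W .
\]
At an atom $y$ of $\mu_x$, the value of $T_\eps f$ is a convex combination of the values of $f$ at atoms within distance $4\eps$ of $y$.

Suppose that $f(x,\cdot)$ is $\Lambda$-Lipschitz on the atoms of $\mu_x$ for a.e.\ $x$. Then $T_\eps f$ is $C\Lambda$-Lipschitz on them. For $|y-z|\ge\eps$ this follows from $|T_\eps f-f|\le4\eps\Lambda$. For $|y-z|<\eps$ it follows from
\[
T_\eps f(y)-T_\eps f(z)=\sum_a(\theta_a(y)-\theta_a(z))(\bar f_a-f(y)).
\]
Moreover $DT_\eps f=\sum_a\big(\theta_aG_{f,a}+(\bar f_a-f)D\theta_a\big)$. So \eqref{Gf} gives, with $C$ independent of $\eps$,
\begin{equation}\label{DT}
\av{|DT_\eps f|^2}\le C\av{|Df|^2+\Lambda^2|A|^2}\qquad\text{a.e.\ in }U.
\end{equation}

\emph{Step 4: merging nearby atoms.} Let $f,g$ be as in \eqref{jac}. Put $J=K^2$, $\eps_j=5^{-j}\eps$ and
\[
f^\eps=T_{\eps_J}\cdots T_{\eps_1}f,\qquad g^\eps=T_{\eps_J}\cdots T_{\eps_1}g .
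\]
We claim that $f^\eps$ and $g^\eps$ take equal values at any two atoms of $\mu_x$ whose distance is less than $\eps_J$.

The $J$ intervals $[\eps_j,4\eps_j]$ are disjoint, so one of them contains no distance between two atoms of $\mu_x$. For this $j$, being at distance less than $\eps_j$ is an equivalence relation on the atoms. If $\theta_a(y)\ne0$ at scale $\eps_j$, then $\vartheta_a$ equals $1$ on the class of the atom $y$ and vanishes at all other atoms. So $T_{\eps_j}$ replaces a function by its mean on each class. The later operators average only within classes, and so they change nothing. This proves the claim.

Now take $\theta_a,\vartheta_a$ at scale $\eps'=\eps_J/6$. By the claim, $f^\eps$ equals its local average at every atom in $B_{2\eps'}(y_a)$. Apply \eqref{prod} with a cutoff equal to $1$ on $B_{\eps'}(y_a)$, and use locality. This shows that $Df^\eps=G_{f^\eps,a}$ $\mu$-a.e.\ on $U\times B_{\eps'}(y_a)$. The same holds for $g^\eps$. So \eqref{jac0} reads
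\[
\int\big(\theta_aDf^\eps+f^\eps(D\theta_a+\theta_ab)\big)\wedge Dg^\eps\,d\mu=0 .
\]
Summing over $a$ gives \eqref{jac} for $f^\eps$ and $g^\eps$.

Let $E_\eps$ be the set of $x$ for which distinct atoms of $\mu_x$ are more than $\eps$ apart. Then $E_\eps$ increases to $U$ as $\eps\downarrow0$. Over $E_\eps$ we have $f^\eps=f$ and $g^\eps=g$ $\mu$-a.e., and by locality the derivatives agree as well. Applying \eqref{DT} $J$ times gives
\[
\av{|(Df^\eps+f^\eps b)\wedge Dg^\eps|}\le C\av{1+|A|^2}\in L^1(U),
\]
with $C$ independent of $\eps$. Dominated convergence proves \eqref{jac}.
\end{proof}

\subsection{An estimate on annuli}
Let $\mathcal R=B_{1/2}\setminus\overline B_{1/4}$ and $\mathcal R'=B_1\setminus\overline B_{1/8}$. Let $Q(\cdot,\cdot)$ be the symmetric bilinear form of $Q$, and put
\[
q(u)=\sup\big\{2Q(r^{1-n/2}\cc,\phi)-Q(\phi):\ \phi\text{ a test function supported in }\mathcal R'\big\}\ \ge0 .
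\]
If $q(u)$ is finite, then $Q(r^{1-n/2}\cc,\phi)^2\le q(u)\,Q(\phi)$ for all such $\phi$.

\begin{lemma}\label{ann}
Let $n\ge3$ and $\eps>0$. There are $\delta,C>0$, depending only on $n,m,\eps$, such that
\[
\int_{\mathcal R}|\nabla u|^2\le\eps\int_{\mathcal R'}|\nabla u|^2+C\Big(\int_{\mathcal R'}|u_r|^2+q(u)\Big)
\]
whenever $u$ is $\delta$-flat, with $u\ge0$ in the boundary case.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of such solutions, whose index we suppress, with
\[
\delta\to0,\qquad\int_{\mathcal R'}|\nabla u|^2=1,\qquad\int_{\mathcal R}|\nabla u|^2>\eps,\qquad\int_{\mathcal R'}|u_r|^2+q(u)\to0 .
\]
Pass to a subsequence that stays in one of the two cases and along which $\mu[u_i]\rightharpoonup\mu^i$ on $\mathcal R'\times\Sp$. Put $\mu=\sum_i\mu^i$ and $s=x\cdot\nu$. Then $\mu\ne0$. Also $\int_{\mathcal R'}w_i^2s_i^2\to0$, so $s=0$ $\mu$-a.e. By Lemma \ref{sz}(i) and the Cauchy--Schwarz inequality, we may assume that the sums over $i$ of the images of $A_iw_i^2dx$ under $x\mapsto(x,\nu_i)$ converge weakly to $A\mu$. Here $A\in L^2_{loc}(\mu)$ is symmetric and traceless.

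\emph{Step 1: the reaction term disappears.} Let $h$ be admissible. It may vary along the sequence, provided that it stays bounded in $C^1$ and is supported in a fixed compact subset of $\mathcal R'\times\Sp$. We claim that
\begin{equation}\label{react}
\sum_i\int w_ih_i\,\Delta u_i\to0 .
\end{equation}
Let $\phi_i=r^{n/2-1}w_ih_i$. By Lemma \ref{sz}(ii), $Q(\phi)$ is bounded. Hence $\int\phi\cdot L(r^{1-n/2}\cc)\to0$. By \eqref{Lc}, on $\mathcal R'$ we have
\[
r^{n/2-1}L(r^{1-n/2}\cc)=-2\Delta u+(n-2)u_{rr}+E^{ab}\partial_{ab}u+O(|u_r|+\delta|\nabla u|),
\]
with $\|E\|_{C^1}\le C\delta$. The last term contributes $o(1)$. We show that the second and third terms also do, one component at a time, and we drop the index $i$.

Write $D^2u=wA+\Delta u\,\nu\otimes\nu$, and apply \eqref{divh} to the admissible function $h\,\nu\cdot E\nu$. This gives $\int whE^{ab}\partial_{ab}u=O(\delta)$. Next, with $g=h/r^2$,
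\[
\int wh\,u_{rr}=\int w^2g\ x\cdot Ax+\int w\,gs^2\Delta u .
\]
Note that $\int w^2|s|(1+|A|)\to0$ on compact subsets of $\mathcal R'$. So the last integral tends to zero, by \eqref{divh} applied to $gs^2$. For the other one, integrate \eqref{divZ} with $Z=gs(x-s\nu)$, which is orthogonal to $\nu$. Since $Ds=\nu+A(x-s\nu)$, we get
\[
0=\int w^2(\Div Z+2Z\cdot A\nu)=\int w^2g\ x\cdot Ax+o(1).
\]
This proves \eqref{react}.

\emph{Step 2: the limit equation.} In the interior case, integrate \eqref{divZ}, sum over $i$, and use \eqref{react} with $h=Z\cdot\nu$. In the limit we obtain \eqref{kin} on $\mathcal R'$.

In the boundary case, suppose first that $Z(x,e_n)\cdot e_n=0$ on $\{x_n=0\}$. Let $\chi\in C_c^\infty(\mathcal R')$ equal $1$ on the projection of the support of $Z$, and put
\[
\widetilde Z=Z-\chi(x)\,\big[Z\big((x',\gamma(x')),N\big)\cdot N\big]\,N .
\]
Then $\widetilde Z\to Z$ in $C^1$, and $\widetilde Z(x,N)\cdot N=0$ on $\Sigma$. So $w_i^2\widetilde Z$ has no flux through $\Sigma$, and $\widetilde Z\cdot\nu$ is admissible. As before, \eqref{kin} holds for this $Z$.

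Let $\sigma$ be the reflection across $\{x_n=0\}$. Let $\mu^*$ and $A^*\mu^*$ be the images of $\mu$ and $-\sigma A\sigma\,\mu$ under $(x,\nu)\mapsto(\sigma x,-\sigma\nu)$. For arbitrary $Z$ put $Z^*(x,\nu)=\sigma Z(\sigma x,-\sigma\nu)$. The integral in \eqref{kin} for $(\mu^*,A^*,Z)$ equals the one for $(\mu,A,Z^*)$. Moreover $(Z+Z^*)(x,e_n)\cdot e_n=0$ on $\{x_n=0\}$. We now replace $\mu$ by $\mu+\mu^*$ and $A\mu$ by $A\mu+A^*\mu^*$. Then \eqref{kin} holds for all $Z$, and still $s=0$ $\mu$-a.e.

\emph{Step 3: the contradiction.} Take $Z=Z(x)$ in \eqref{kin}. This shows that the gradient of the projection of $\mu$ to $\mathcal R'$ is a Radon measure. So the projection is $\rho\,dx$ with $\rho\in BV_{loc}$, and $\nabla\rho=2\av{A\nu}$. In particular, each $\mu^i$ has an absolutely continuous projection. Lemma \ref{cross} applies to it in balls compactly contained in $\mathcal R'$, or in $\mathcal R'\cap\{x_n>0\}$ in the boundary case. Hence $\mu_x$ consists of at most $2m$ atoms for a.e.\ $x$. By Lemma \ref{bochner},
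\[
\Delta\rho=2\av{|A|^2}\qquad\text{in }\mathcal R' .
\]
Replace $Z$ by $sZ$ in \eqref{kin}. Since $s=0$ $\mu$-a.e., we get $Ds=0$, that is, $Ax=-\nu$ $\mu$-a.e. The matrix $A$ is symmetric and $\nu\perp x$, so $x\cdot A\nu=-1$ and $|A|^2\ge2r^{-2}$. Therefore
\[
x\cdot\nabla\rho=-2\rho,\qquad\Delta\rho\ge4r^{-2}\rho .
\]
By the first relation, the spherical mean of $\rho$ is $\kappa r^{-2}$, and $\kappa>0$ because $\mu\neq0$. The second relation then gives $(8-2n)\kappa\ge4\kappa$. This is false for $n\ge3$.
\end{proof}

\subsection{Proof of Theorem \ref{reg}}
We first show that there are $\alpha,\delta>0$, depending only on $n$ and $m$, such that
\begin{equation}\label{decay}
\int_{B_s}|\nabla u|^2\le Cs^{n-2+2\alpha}\int_{B_1}|\nabla u|^2\qquad\text{for }0<s\le1
\end{equation}
whenever $u$ is $\delta$-flat, with $u\ge0$ in the boundary case. By adding a variable we may assume $3\le n\le9$.

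Put $\mathcal E(s)=\int_{B_s}r^{2-n}|\nabla u|^2<\infty$ and $\Phi=r^{1-n/2}\xi\cc$. Take $\eta=\max\{r,s\}^{1-n/2}\xi$ in Lemma \ref{dil} and let $s\to0$. Since $\cc=O(r)$, we have $\eta\cc\to\Phi$ in $H^1_0(\Omega)$. We obtain
\begin{equation}\label{key}
Q(\Phi)+\frac{(n-2)(10-n)}4\int_{B_{1/2}}r^{2-n}|u_r|^2\le C\big(\mathcal E(1)-\mathcal E(\tfrac14)\big)+C\delta\,\mathcal E(1).
\end{equation}
The coefficient on the left is positive because $3\le n\le9$.

For $j\ge1$ the annuli $2^{-j}\mathcal R'$ lie in $B_{1/2}$, where $\xi=1$. By scaling, $q(u(2^{-j}\cdot))$ is the supremum of $2Q(\Phi,\phi_j)-Q(\phi_j)$ over test functions $\phi_j$ supported in $2^{-j}\mathcal R'$. For $j$ in one residue class modulo $3$, these annuli are disjoint. For a finite sum $\phi=\sum\phi_j$ over such $j$, stability gives
\[
\sum_j\big(2Q(\Phi,\phi_j)-Q(\phi_j)\big)=Q(\Phi)-Q(\Phi-\phi)\le Q(\Phi).
\]
Hence $\sum_{j\ge1}q(u(2^{-j}\cdot))\le3Q(\Phi)$. Apply Lemma \ref{ann} to each $u(2^{-j}\cdot)$, sum over $j\ge1$, and use \eqref{key}. This gives
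\[
\mathcal E(\tfrac14)\le(C\eps+C_\eps\delta)\,\mathcal E(1)+C_\eps\big(\mathcal E(1)-\mathcal E(\tfrac14)\big).
\]
Choose $\eps$, and then $\delta$, so that $C\eps+C_\eps\delta\le\frac12$. Then $\mathcal E(\frac14)\le\theta\mathcal E(1)$ with $\theta=\theta(n,m)<1$. In particular $(1-\theta)\mathcal E(1)\le\mathcal E(1)-\mathcal E(\frac14)\le C\int_{B_1}|\nabla u|^2$. By scaling, $\mathcal E(4^{-k})\le\theta^k\mathcal E(1)$ for all $k$. This proves \eqref{decay}.

\emph{Proof of {\rm(i)} and {\rm(iii)}.} Part (i) follows from the interior case of \eqref{decay} and Morrey's Dirichlet growth theorem. For (iii), note that at a fixed small scale depending on $\Omega$, the solution is $\delta$-flat around every boundary point. Let $x\in\overline\Omega$ and $d=\operatorname{dist}(x,\partial\Omega)$, and let $x_0$ be a nearest boundary point. For $s\ge d$, apply \eqref{decay} at $x_0$, using $B_s(x)\subset B_{2s}(x_0)$. For $s<d$, first apply the interior case in $B_d(x)$. In both cases
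\[
\int_{B_s(x)\cap\Omega}|\nabla u|^2\le Cs^{n-2+2\alpha}\int_\Omega|\nabla u|^2 .
\]
Morrey's theorem, applied to the extension of $u$ by zero, gives (iii).

\emph{Proof of {\rm(ii)}.} Let $x\in\Omega$, with $d$ and $x_0$ as above. Lemma \ref{morrey} needs no sign condition on $u$. It gives
\[
d^{2-n}\int_{B_{2d}(x_0)\cap\Omega}|\nabla u|^2\le C\int_\Omega|\nabla u|^2
\]
(for $n=2$ this is trivial). Since $u=0$ on $\partial\Omega$, Poincar\'e's inequality bounds the mean of $|u|$ over $B_{d/2}(x)$ by $C\|\nabla u\|_{L^2(\Omega)}$. Part (i), rescaled to $B_d(x)$, bounds the oscillation of $u$ on $B_{d/2}(x)$ by the same quantity. This proves (ii).

\emph{Proof of {\rm(iv)}.} By (S), $H=\nabla F$ with $F(0)=0$. The hypotheses give
\[
0\le F(u)=\int_0^1u\cdot H(tu)\,dt\le u\cdot H(u),\qquad\int_\Omega u\cdot H(u)=\int_\Omega|\nabla u|^2 .
\]
The tensor $\partial_au\cdot\partial_bu+(F(u)-\frac12|\nabla u|^2)\delta_{ab}$ is divergence free. Testing it with a smooth extension of the normal gives
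\[
\int_{\partial\Omega}|\nabla u|^2\le C\int_\Omega\big(|\nabla u|^2+F(u)\big)\le C\int_\Omega|\nabla u|^2 .
\]
Hence $\int_\Omega H_i(u)=\int_{\partial\Omega}|\nabla u_i|\le C\|\nabla u\|_{L^2}$. It follows that $\|\nabla u\|_{L^2}^2\le C\|u\|_{L^\infty}\|\nabla u\|_{L^2}$. By (iii) and interpolation,
\[
\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^\infty(\Omega)}\le\tfrac12\|u\|_{C^\alpha(\overline\Omega)}+C\|u\|_{L^1(\Omega)} .
\]
This completes the proof. \qed

\begin{remark}[Extremal solutions]
The system $-\Delta u_i=\lambda_iH_i(u)$, with $\lambda_i>0$, is symmetric in the unknowns $u_i/\sqrt{\lambda_i}$. So Theorem \ref{reg} applies to these unknowns. Let $H$ be as in (iv), let $n\le9$, and let $\Omega$ be any bounded smooth domain. Then every $L^1$ limit of nonnegative classical stable solutions of the Dirichlet problem, with parameters converging in $(0,\infty)^m$, is H\"older continuous and hence classical. This covers the extremal solutions of the gradient system $H=\nabla\big(f(u_1)g(u_2)\big)$ of \cite{CF}.
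\end{remark}

\begin{remark}[Growth of entire solutions]
Let $n\le9$. By \eqref{decay}, every nonconstant stable solution in $\R^n$ satisfies $\int_{B_R}|\nabla u|^2\ge cR^{n-2+2\alpha}$ for large $R$, whatever the sign of $H$. If $H(u)\ge0$, the proof of Theorem \ref{liou} then gives $\ell(R)\le-cR^\alpha$.
\end{remark}

\begin{remark}[Sharpness]
For $n\ge10$ the estimates of Theorem \ref{reg} fail, since $-2\log|x|$ is the extremal solution of the Gelfand problem in $B_1$ (see \cite{CFRS}). Rescaling the solution of Theorem \ref{nonsym} shows that (i) fails without (S) for all $n\ge3$. Rescaling the locally minimizing Ginzburg--Landau vortex in $\R^3$ \cite{MP} shows that (S) and \eqref{Q} do not suffice without (C). Rescaling the solutions of Theorem \ref{slow} shows that $\inf_m\alpha(n,m)=0$ for $7\le n\le9$. Monotonicity cannot be dropped in (iv): for $m=1$ and $H(u)=k(1-u)_+^2$, the solutions are stable, lie between $0$ and $1$, and tend to $1$ in $\Omega$ as $k\to\infty$.

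The proof does not give an explicit value of $\alpha$. For solutions that change sign it gives the global bound (ii), but we do not know whether (iii) holds for them.
\end{remark}

\end{document}
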